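\documentclass[12pt,letterpaper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{question}[thm]{Question}
\newtheorem{defnot}[thm]{Definitions and notation}
\numberwithin{equation}{thm}
\renewcommand{\theenumi}{\thethm.\arabic{enumi}}
\renewcommand{\labelenumi}{(\theenumi)}

\newcommand{\sE}{\mathscr E}
\newcommand{\sF}{\mathscr F}
\newcommand{\sH}{\mathscr H}
\newcommand{\sK}{\mathscr K}
\newcommand{\sL}{\mathscr L}
\newcommand{\sM}{\mathscr M}
\newcommand{\sN}{\mathscr N}
\newcommand{\sO}{\mathscr O}
\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\fm}{\mathfrak m}
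\newcommand{\fV}{\mathfrak V}
\newcommand{\fY}{\mathfrak Y}
\newcommand{\wt}{\widetilde}
\newcommand{\nm}[1]{\lVert #1\rVert}
\newcommand{\snm}[1]{\lVert #1\rVert_{\sup}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spf}{Spf}

\begin{document}

\title[Counting zeros of one-forms]{Counting zeros of holomorphic one-forms on varieties of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Holomorphic one-forms on smooth projective varieties of general type are known to have zeros. We prove that on a variety $X$ of dimension $n$ there are at least $\vol(X)/(n+1)^{n-1}$ of them, counted with multiplicity. Ball quotients attain this bound in every dimension. The proof uses $p$-adic Hodge theory.
\end{abstract}

\maketitle

\section{Introduction}

On a compact Riemann surface the number of zeros of a holomorphic one-form is the degree of the canonical class. In higher dimension even the existence of a zero is a delicate matter. For varieties of general type it was established by Carrell for surfaces \cite{Car74}, by Zhang when the canonical class is ample \cite{Zha97}, and by Luo and Zhang for threefolds \cite{LZ05}. Hacon and Kov\'acs proved it for smooth minimal varieties and for varieties with simple Albanese variety \cite{HK05}. The general case is due to Popa and Schnell.

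\begin{thm}[\cite{PS14}]\label{PS}
Every holomorphic one-form on a smooth complex projective variety of general type has a zero.
\end{thm}

This theorem has since been reproved \cite{Vil21} and extended to logarithmic forms \cite{Wei17}. Manifolds carrying a one-form without zeros have been classified birationally under the assumption that they have a good minimal model, see \cite{Chu24}, \cite{HWZ24}, and \cite{Pie26} for the K\"ahler case.

Theorem~\ref{PS} produces one zero, and we would like to know how many there are. If a one-form on an $n$-dimensional variety $X$ has finitely many zeros, then their number is $c_n(\Omega_X)=(-1)^n\chi_{\rm top}(X)$. For a surface of general type the Bogomolov--Miyaoka--Yau inequality \cite{Miy77}, \cite{Yau77} says that this is at least $\vol(X)/3$.

In higher dimension the Miyaoka--Yau inequality concerns $c_2$ rather than $c_n$. In fact there is no lower bound for $(-1)^n\chi_{\rm top}(X)$ in terms of the volume that is valid for all varieties of general type: blowing up a point of a threefold lowers it by $2$ and keeps the volume. So any argument has to use the one-form. On the other hand, a ball quotient satisfies $K_X^n=(n+1)^{n-1}c_n(\Omega_X)$, and this suggests what the best constant could be. We prove that it is the correct one.

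\begin{thm}[=Theorem~\ref{main}]\label{M1}
Let $X$ be a smooth complex projective variety of dimension $n\geq1$ and let $\theta\in H^0(X,\Omega_X)$. Then
\[
\length Z(\theta)\ \geq\ \frac{\vol(X)}{(n+1)^{n-1}}.
\]
\end{thm}

No minimality or positivity is assumed, and the zeros may be degenerate. The statement extends at once to compact K\"ahler manifolds, since those of positive volume are projective.

\begin{thm}[=Theorem~\ref{sharp}]\label{M2}
For every $n\geq 1$ there are a canonically polarized manifold $X$ of dimension $n$ and a one-form on $X$ for which equality holds in \eqref{M1}.
\end{thm}

As a consequence we obtain an optimal inequality of Bogomolov--Miyaoka--Yau type for the top Chern class.

\begin{cor}[=Corollary~\ref{alb}]
If the Albanese morphism of a smooth complex projective variety $X$ of dimension $n\geq 1$ is finite, then $\vol(X)\leq (n+1)^{n-1}(-1)^n\chi_{\rm top}(X)$.
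\end{cor}

The proof of \eqref{M1} uses neither \eqref{PS} nor the Miyaoka--Yau inequality. Its starting point is the idea of \cite{Zha97} and \cite{HK05} to play a Koszul complex against a vanishing theorem of Nakano type. We do this with a bundle of rank $n+1$ on a space of dimension $n+1$, which accounts for the constant. The bundle is the Faltings extension $\sE$ of $\Omega_X$ by $\sO$, which exists after passing to a $p$-adic field. It is the counterpart of the Higgs bundle $\sO_X\oplus\Omega_X$ in the proofs of the Miyaoka--Yau inequality by Simpson \cite{Sim88} and Langer \cite{Lan15}.

The form $\theta$ determines a section of $\sE(1)$ on a twisted form of $X\times\bP^1$, and the class of its Koszul complex is non-zero along the section at infinity (\S3). If the volume is too large, a dimension count in the manner of Siegel's lemma yields a semipositive metric for which this class is integral (\S4). This contradicts Bhatt's almost Kodaira vanishing theorem (\S2, \S5).

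We do not determine the case of equality. For $n\leq2$ the answer to the following question is known to be positive.

\begin{question}
If $X$ is of general type and equality holds in \eqref{M1}, is $X$ a ball quotient?
\end{question}

\begin{defnot}\label{conv}
The \emph{volume} of $X$ is $\vol(X)=\limsup n!\,h^0(X,\omega_X^m)/m^n$. It is positive exactly when $X$ is of general type. The zero scheme of $\theta$ is denoted by $Z(\theta)$, and its length is $\infty$ if it is not finite.

We write $C=\bC_p$, with ring of integers $\sO_C$ and maximal ideal $\fm$. For $\varepsilon\in\bQ$, $p^\varepsilon$ is an element of $C$ of absolute value $|p|^\varepsilon$. An $\sO_C$-module is \emph{almost zero} if $\fm$ kills it. Varieties over $C$ are also regarded as adic spaces and as diamonds \cite{Sch17}. Then $\sO\supset\sO^+$ are the completed structure sheaves on the $v$-site, and cohomology of modules over them is $v$-cohomology. For the sheaves used here, on smooth varieties and their pro-\'etale covers, this almost agrees with the pro-\'etale cohomology of \cite{Sch13}, cf.\ \cite{MW20}.

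A \emph{lattice} in a vector bundle is a locally free $\sO^+$-submodule that generates it. A lattice defines a norm at each point, where ``point'' means point of rank one. A local section whose norm is $<1$ at all points lies in the lattice.
\end{defnot}

\section{A vanishing theorem}

Let $Y$ be a smooth projective variety over $C$, possibly disconnected, and let $\Lambda$ be an ample line bundle on $Y$. Finitely many sections $f_j\in H^0(Y,\Lambda^q)$ without common zeros define
\[
\sM=\{v\in\Lambda^{-1}\mid v^qf_j\in\sO^+\text{ for all }j\}.
\]
This is a lattice, because it becomes free after extracting a $q$-th root of $f_j$ on the open set where $f_j$ is largest. We call it a \emph{Fubini--Study lattice} of exponent $q$. This section is devoted to the following statement.

\begin{thm}\label{van}
Let $Y$ be of pure dimension $d$ and let $\sM\subset\Lambda^{-1}$ be a Fubini--Study lattice. Then $H^i(Y,\sM/p^N)$ is almost zero for all $i<d$ and $N\geq1$.
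\end{thm}

For $q=1$ this is a case of Bhatt's almost Kodaira vanishing theorem, see \cite{Bha20} and \cite[Theorem 2.1.1]{LP26}. We need arbitrary exponents, so we include a derivation from the following results of Zavyalov.

\begin{thm}[\cite{Zav1}, \cite{Zav2}]\label{zav}
Let $\fY$ be a proper admissible formal $\sO_C$-scheme with reduced special fibre, whose generic fibre $Y$ is smooth of pure dimension $d$. Let $\fY_0$ be its reduction modulo $p$, let $\nu$ be the specialization morphism, and set $\sK=R\nu_*(\sO^+/p)$.
\begin{enumerate}
\item\label{z1} The cohomology sheaves of $\sK$ are almost coherent, and they are almost zero in degrees outside $[0,d]$.
\item\label{z2} For every line bundle $\sH$ on $\fY$ there is an almost isomorphism
\[
R\Gamma(\fY_0,\sK\otimes\sH^{-1})\simeq R\Hom\bigl(R\Gamma(\fY_0,\sK\otimes\sH),\sO_C/p\bigr)[-2d].
\]
\end{enumerate}
\end{thm}

Here \eqref{z2} is the self-duality of $\sK$ combined with almost Grothendieck duality on $\fY_0$, see \cite[\S1.2, (5) and (6)]{Zav2}.

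\begin{proof}[Proof of Theorem~\ref{van}]
Suppose first that $q$ is a power of $p$. It is enough to treat $N=1$. The $f_j$ define a finite morphism from $Y$ to a projective space. Let $\fY$ be the normalization in $Y$ of the formal projective space over $\sO_C$. It is finite over that space and has reduced special fibre, as $C$ is algebraically closed. The pull-back $\sH$ of $\sO(1)$ is ample, and $\sM^{\otimes q}=\nu^*\sH^{-1}$.

An almost coherent sheaf can be approximated by a coherent one up to a kernel and a cokernel killed by any prescribed positive power of $p$. Hence by \eqref{z1} and Serre vanishing, given $\varepsilon>0$, the groups $H^i(\fY_0,\sK\otimes\sH^\ell)$ with $i>d$ are killed by $p^\varepsilon$ for $\ell\gg0$. Since $\varepsilon$ is arbitrary, \eqref{z2} and the projection formula give the same conclusion for the groups $H^i(Y,\sM^{\otimes q\ell}/p)$ with $i<d$.

Take $q\ell=p^k$. Raising to the power $p^k$ is a Frobenius-semilinear isomorphism of $v$-sheaves
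\[
\sM/p^{1/p^k}\longrightarrow\sM^{\otimes p^k}/p.
\]
So $H^i(Y,\sM/p^{1/p^k})$ is killed by $p^{\varepsilon/p^k}$ for $i<d$. The sheaf $\sM/p$ has a filtration with $p^k$ quotients, each isomorphic to $\sM/p^{1/p^k}$. Thus $H^i(Y,\sM/p)$ is killed by $p^\varepsilon$ for every $\varepsilon>0$.

Now let $q$ be arbitrary. For $k\gg0$ write $p^k=q\ell+q'$, where $q'$ belongs to a fixed finite set of integers for which $\Lambda^{q'}$ is globally generated. Fix generators $g_i$ of each such $\Lambda^{q'}$. The products $f_j^\ell g_i$ define a Fubini--Study lattice $\sM'$ of exponent $p^k$, and the ratio of the norms of $\sM'$ and $\sM$ tends uniformly to $1$ as $k\to\infty$. So for $k$ large $p^{2\varepsilon}\sM\subset p^\varepsilon\sM'\subset\sM$, and multiplication by $p^{2\varepsilon}$ on $\sM/p^N$ factors through $\sM'/p^N$. The first case now applies.
\end{proof}

\section{The Koszul class}

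In this section we attach a cohomology class to a one-form and show that it does not vanish. The following notation is in force until the end of \S5.

\begin{notation}\label{setup}
Let $X$ be a smooth complex projective variety of dimension $n\geq1$, and let $\theta$ be a one-form whose zero scheme $Z$ is finite, of length $\mu\geq0$. Suppose that we are given a birational morphism $\pi:X'\to X$ from a smooth projective variety, and an effective $\bQ$-divisor $D$ on $X'$ with simple normal crossing support, such that
\[
A=\pi^*K_X-D
\]
is ample. By Kawamata's covering lemma \cite[4.1.12]{Laz04} there is a finite cover $W\to X'$, with $W$ smooth and connected, on which $D$ becomes an integral divisor. Let $\phi:W\to X$ be the induced morphism. Then $\sL=\phi^*\omega_X(-D)$ is an ample line bundle on $W$. Let $\tau\in H^0(W,\phi^*\omega_X\otimes\sL^{-1})$ be the equation of $D$.

All these data are defined over a finitely generated subring of $\bC$. We may assume that $X$ and $W$ extend to smooth projective schemes over it with geometrically integral fibres, that $\phi$, $\sL$ and $\tau$ extend, and that $\sL$ is relatively ample. By \cite{Cas76} this ring embeds in $\bZ_p$ for some prime $p$. We fix an embedding and extend scalars to $C$. This changes neither $\mu$ nor $A^n$.

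The integral models give lattices in $\Omega_X$, $\omega_X$ and $\sL$, marked with a superscript $+$. On $\bP^1$ we use the standard lattice in $\sO(1)$. The resulting norms are denoted by $\nm{\cdot}$. Note that $\nm\tau\leq1$.
\end{notation}

We collect what we need from $p$-adic Hodge theory. If $V$ is an affinoid with an \'etale map $(x_1,\dots,x_n)$ to the unit torus, then $V_\infty\to V$ denotes the torsor under $\Delta=\bZ_p^n$ obtained by adjoining all $p$-power roots of the $x_i$.

\begin{thm}[{\cite[4.6, 4.10, 5.1, 6.10, 6.14]{Sch13}}]\label{pht}
\leavevmode
\begin{enumerate}
\item\label{h1} The natural map $H^1(X,\bZ_p)\otimes C\to H^1(X,\sO)$ is an isomorphism.
\item\label{h2} Suppose that the map from $V$ to the torus is a composite of rational embeddings and finite \'etale maps, or is the generic fibre of a formal \'etale map. Then $V_\infty$ and its pro-finite \'etale covers are affinoid perfectoid. On each of them the functions from finite levels are dense, and the higher cohomology of $\sO^+$ and of $\sO^+/p^N$ is almost zero.
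\item\label{h3} There is an exact sequence of $v$-vector bundles on $X$, the Faltings extension,
\[
0\longrightarrow\sO\cdot e\longrightarrow\sE\longrightarrow\Omega_X\longrightarrow0.
\]
If $V$ is as in \eqref{h2}, \'etale over $X$, and defined over $\bQ_p$ together with its chart, then over $V_\infty$ the forms $d\log x_i$ have lifts $\epsilon_i$ to $\sE$ such that $\gamma\epsilon_i=\epsilon_i+c_0\gamma_ie$ for $\gamma=(\gamma_1,\dots,\gamma_n)\in\Delta$. Here $c_0$ is a non-zero constant.
\end{enumerate}
\end{thm}

Since $X$ is quasi-compact, a multiple of the extension class is integral. So after rescaling $e$ there is a lattice $\sE^+\subset\sE$ that is an extension of $\Omega_X^+$ by $\sO^+\cdot e$. In particular $\det\sE^+=\omega_X^+$.

Let $\Gamma=\Hom(H^1(X,\bZ_p),\bZ_p)$, let $\wt X\to X$ be the tautological $\Gamma$-torsor, and set $\wt X_k=\wt X/p^k\Gamma$. By \eqref{h1} the obstruction to lifting $\theta$ to $\sE$ is given by a continuous homomorphism $\Gamma\to C$. Thus there are a lift $\wt\theta\in H^0(\wt X,\sE)$ and a continuous homomorphism $c:\Gamma\to C$ with
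\[
\gamma^*\wt\theta=\wt\theta+c(\gamma)e\qquad(\gamma\in\Gamma).
\]
Multiplying $\theta$ by a constant, we may assume that $\nm{\wt\theta}\leq|p|$. Then also $|c|\leq|p|$.

Let $\wt W$ and $\wt W_k$ be the pull-backs of $\wt X$ and $\wt X_k$ to $W$, and put
\[
\wt Y=\wt W\times\bP^1,\qquad Y_k=\wt W_k\times\bP^1,\qquad\Lambda=\sL\boxtimes\sO(n+1).
\]
Let $t=T_1/T_0$ be the coordinate on $\bP^1$. We let $\Gamma$ act on $\wt Y$ and on $Y_k$ by
\[
\gamma(x,t)=(\gamma x,\,t-c(\gamma)),
\]
and on $\sO(1)$ by $\gamma^*T_0=T_0$ and $\gamma^*T_1=T_1-c(\gamma)T_0$. This preserves all our lattices. The action on $\wt Y$ is free, so $\wt Y$ is a $\Gamma$-torsor over the quotient $v$-sheaf
\[
P=\wt Y/\Gamma.
\]
The bundle $\Lambda$ descends to $P$. So does the section
\[
s=T_1e+T_0\wt\theta
\]
of $\sE(1)$, because it is invariant. We have $\nm s\leq1$ everywhere, and $\nm s=1$ where $|t|>1$. The equation $T_0=0$ defines the \emph{section at infinity} $W\subset P$. Along it $T_1$ trivializes $\sO(1)$, and $s=e$.

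On the open set $P^\circ=\{s\neq0\}$ the section $s$ embeds $\sO(-1)$ in $\sE$, and $\sN=\sO(-1)\cap\sE^+$ is locally a direct summand of $\sE^+$. Hence the Koszul complex
\[
0\to\sN^{n+1}\otimes{\textstyle\bigwedge^{n+1}}(\sE^+)^\vee\to\dots\to\sN\otimes(\sE^+)^\vee\to\sO^+\to0
\]
is exact on $P^\circ$. Call its first term $\sF$. It is a lattice in $\phi^*\omega_X^{-1}(-n-1)$ whose local sections $v$ satisfy
\begin{equation*}\tag{$\star$}
\nm v\leq\nm s^{-(n+1)}.
\end{equation*}
The complex defines the \emph{Koszul class}
\[
\kappa\in H^n(P^\circ,\sF).
\]

Choose a non-empty affine open subset $\fV=\Spf R$ of the formal model of $W$, defined over $\bZ_p$, that is \'etale over a formal torus and on which $\sL$ is trivial. We may arrange that on its generic fibre $V$ the morphism $\phi$ is \'etale and $\tau$ has no zeros. Regard $V$ as part of the section at infinity, and set
\[
\delta=\tau\cdot\kappa|_V\in H^n(V,(\sL^{-1})^+)=H^n(V,\sO^+).
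\]
An open subset $V'\subset V$ will be called \emph{large} if it is the generic fibre of a non-empty affine open subset of $\fV$.

\begin{prop}\label{nonvan}
For every non-zero $\lambda\in\sO_C$ there is an $N\geq 1$ such that $\lambda\delta$ has non-zero image in $H^n(V',\sO^+/p^N)$ for all large $V'\subset V$.
\end{prop}

\begin{proof}
Let $V'$ be the generic fibre of $\Spf R'$, and let $R'_\infty$ be the completion of the ring obtained from $R'$ by adjoining all $p$-power roots of the $x_i$. By \eqref{h2} the maps
\[
H^n(\Delta,R'_\infty)\to H^n(V',\sO^+),\qquad H^n(\Delta,R'_\infty/p^N)\to H^n(V',\sO^+/p^N)
\]
are almost isomorphisms. The $\Delta$-module $R'_\infty$ is the completed direct sum of the $R'x^a$ with $a\in(\bZ[1/p]\cap[0,1))^n$. Multiply a class by $p$, lift it to group cohomology, project to the summand $a=0$, and use $H^n(\Delta,R')=R'$. This defines $\sO_C$-linear maps
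\[
\rho:H^n(V',\sO^+)\to R',\qquad\rho:H^n(V',\sO^+/p^N)\to R'/p^N.
\]
They are well defined because no non-zero element of the targets is killed by $\fm$. They are compatible with reduction modulo $p^N$ and with restriction from $V$ to $V'$.

We claim that $\rho(\delta)\in R$ is non-zero. Let $e^*,\partial_1,\dots,\partial_n$ be the basis of $\sE^\vee$ over $V_\infty$ dual to the basis $e,\epsilon_1,\dots,\epsilon_n$ of \eqref{h3}. The $\partial_i$ are invariant, and $\gamma e^*=e^*-c_0\sum\gamma_i\partial_i$. After inverting $p$, the wedge product with $e^*$ contracts the Koszul complex of $e$. Therefore $\kappa|_V$ is represented, up to sign, by the homogeneous cocycle
\[
\gamma^{(0)}e^*\wedge\dots\wedge\gamma^{(n)}e^*
=\pm c_0^n\det\bigl(\gamma^{(1)}-\gamma^{(0)},\dots,\gamma^{(n)}-\gamma^{(0)}\bigr)\,
e^*\wedge\partial_1\wedge\dots\wedge\partial_n.
\]
The determinant represents $n!$ times a generator of $H^n(\Delta,\bZ_p)$. The last factor is the section of $\omega_V^{-1}$ dual to $d\log x_1\wedge\dots\wedge d\log x_n$, and its product with $\tau$ is a unit of $R[1/p]$. This proves the claim.

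The special fibre of $\fV$ is integral, so $R\to R'$ preserves the supremum norm. Hence any $N$ with $|p|^N<\snm{\lambda\rho(\delta)}$ will do.
\end{proof}

\section{Auxiliary sections}

Next we show that a large volume gives rise to a Fubini--Study lattice adapted to $s$.

\begin{thm}\label{metric}
Assume that $A^n>(n+1)^{n-1}\mu$. Then there are positive constants $B$, $\eta$ and $\alpha$ with the following property. For every $r\in|C^\times|$ with $r\leq1$ there is a $\Gamma$-invariant lattice $\sM\subset\Lambda^{-1}$ on $\wt Y$, pulled back from a Fubini--Study lattice on some $Y_k$, whose norm $w\nm\cdot$ satisfies:
\begin{enumerate}
\item\label{m1} $\nm\tau\, w\leq B\max(\nm s,r)^{n+1+\alpha}$ everywhere;
\item\label{m2} $w\geq\eta$ over some large open subset $V'\subset V$ of the section at infinity.
\end{enumerate}
\end{thm}

The proof needs two lemmas and the following observation. Let $b$ be a function, or a section of the pull-back of a normed line bundle, on a finite flat cover. Let $\sigma_1,\sigma_2,\dots$ be the coefficients of its characteristic polynomial. The roots of this polynomial at a point $y$ of the base are the values of $b$ above $y$. Hence
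\begin{equation*}\tag{$\star\star$}
\max_{y'\mapsto y}\nm{b(y')}=\max_i\nm{\sigma_i(y)}^{1/i}.
\end{equation*}

\begin{lem}\label{schwarz}
Let $U'$ be an affinoid that is finite and flat over the closed polydisc of radius $\varrho\in|C^\times|$ with coordinates $y_1,\dots,y_n$. If $b\in(y_1,\dots,y_n)^j\sO(U')$, then
\[
|b|\leq\snm b\,\bigl(\max_i|y_i|/\varrho\bigr)^j.
\]
\end{lem}

\begin{proof}
The coefficient $\sigma_i$ is a power series that vanishes to order at least $ij$ at the origin, and its supremum is at most $\snm b^i$ by $(\star\star)$. So $|\sigma_i|\leq\snm b^i(\max_h|y_h|/\varrho)^{ij}$, and we conclude by using $(\star\star)$ again.
\end{proof}

The sections will be found on a tower that is larger than $\wt X$. Choose a finite morphism $h:X\to\bP^n$ that is \'etale at the points of $Z$ and maps them into the torus. Let $X_k$ be the fibre product of $\wt X_k\to\bP^n$ with the map $\bP^n\to\bP^n$ that raises the coordinates to the power $p^k$. Then $X_k\to X$ is finite and flat, and it is \'etale over the preimage of the torus. Let $d_k$ be its degree. The pull-backs $X'_k$ and $W_k$ of $X_k$ to $X'$ and $W$ are reduced, being flat and generically \'etale over these. We write $X_\infty$ and $W_\infty$ for the inverse limits.

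Let $H=\pi^*h^*\sO(1)$. Fix $m\geq1$ such that $mA$ is an integral divisor, $mA-jH-K_{X'}$ is ample for $0\leq j\leq n$, and, with $l=m(n+1)$,
\begin{equation*}\tag{$\dagger$}
(l+1)\min_{0\leq j\leq n}\chi(X',mA-jH)>\mu\binom{l+n+1}{n+1}.
\end{equation*}
Such an $m$ exists under the assumption of \eqref{metric}, because the two sides of $(\dagger)$ are
\[
(n+1)A^n\,\frac{m^{n+1}}{n!}+O(m^n)\qquad\text{and}\qquad(n+1)^n\mu\,\frac{m^{n+1}}{n!}+O(m^n).
\]

\begin{lem}\label{aux}
There are constants $B_1\geq1$ and $\eta_1>0$ such that for every $0<r\leq1$ there are an integer $k$ and a section
\[
f=\sum_{j=0}^lg_jT_1^jT_0^{l-j}\in H^0(W_k\times\bP^1,\Lambda^m),\qquad g_j\in H^0(W_k,\sL^m),
\]
with the following properties:
\begin{enumerate}
\item\label{a1} $\snm{g_j}\leq1$ for all $j$;
\item\label{a2} $\nm\tau^m\nm f\leq B_1\max(\nm s,r)^{l+1}$ on $W_\infty\times\bP^1$;
\item\label{a3} $\snm{g_l}\geq\eta_1$.
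\end{enumerate}
\end{lem}

\begin{proof}
All constants in this proof are independent of $r$ and $k$.

\smallskip\noindent
{\sc Step 1: The shape of $s$ near its zeros.}
Around the points of $Z$ choose disjoint small polydiscs, each mapped by $h$ isomorphically onto a polydisc in the torus. On their union choose a basis $\omega_1,\dots,\omega_n$ of $\Omega_X$ and write $\theta=\sum\theta_i\omega_i$. Let $U$ be the subset defined by $|\theta_i|\leq\varrho$ for all $i$. Since the zeros are isolated, we may choose $\varrho$ so small that $(\theta_1,\dots,\theta_n)$ is a finite map from $U$ to the polydisc of radius $\varrho$. It is then also flat. (If $Z$ is empty, so is $U$.)

Let $U_k$ and $U_\infty$ be the preimages of $U$ in $X_k$ and $X_\infty$. After rescaling the coordinates of the torus, \eqref{h2} applies to each component of $U$. So $H^1(U_\infty,\sO)=0$, and the $\omega_i$ lift to sections $e_i$ of $\sE$ over $U_\infty$. Write
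\[
\wt\theta=ae+\sum\theta_ie_i,\qquad a\in\sO(U_\infty).
\]
On $U_\infty\times\{|t|\leq1\}$ we have $s=(t+a)e+\sum\theta_ie_i$. By quasi-compactness, $\nm s$ is bounded there from above and below by positive multiples of
\[
\max(|t+a|,|\theta_1|,\dots,|\theta_n|).
\]
Outside this region $\nm s$ is bounded below by a positive constant. Indeed $\nm s=1$ if $|t|>1$, and $\nm s\geq\nm\theta$ if $|t|\leq1$.

\smallskip\noindent
{\sc Step 2: The dimension count.}
By \eqref{h2} there are $k$ and $a_r\in\sO(U_k)$ with $|a-a_r|\leq r$. Let $I=(\theta_1,\dots,\theta_n)\subset\sO(U_k)$ and $J=(I,t+a_r)\subset\sO(U_k)[t]$. The ideal $J$ has colength $d_k\mu$ and is generated by a regular sequence of length $n+1$. Hence $J^{l+1}$ has colength
\[
d_k\,\mu\binom{l+n+1}{n+1}.
\]

Let $S=H^0(X'_k,mA)$. The push-forward of $\sO_{\bP^n}$ under the power map is a direct sum of line bundles $\sO(-j)$ with $0\leq j\leq n$. Kodaira vanishing on $X'\times_X\wt X_k$, which is \'etale over $X'$, therefore gives
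\[
\dim S\geq d_k\min_{0\leq j\leq n}\chi(X',mA-jH).
\]
We regard $S$ as a subspace of $H^0(W_k,\sL^m)$. Multiplying $g\in S$ by the equation of $mD$ gives a section of the pull-back of $\omega_X^m$ to $X'_k$. By flat base change it comes from a section $g^\natural$ on $X_k$, and $\nm{g^\natural}=\nm\tau^m\nm g$ at the points of $W_k$. Over $U$ we use $\omega_1\wedge\dots\wedge\omega_n$ to view $g^\natural$ as a function.

By $(\dagger)$ there are $g_0,\dots,g_l\in S$, not all zero, such that
\[
f^\natural=\sum g_j^\natural\,t^j\in J^{l+1}.
\]
Normalize them so that $\max_j\snm{g_j}=1$.

\smallskip\noindent
{\sc Step 3: The estimate.}
Write $f^\natural=\sum_{j=0}^lb_j(t+a_r)^j$. Then $b_j\in I^{l+1-j}$. The $g_j^\natural$ and $a_r$ are bounded on $U_k$ by constants, and hence so are the $b_j$. Lemma~\ref{schwarz}, applied to the finite flat map $(\theta_1,\dots,\theta_n)$ on $U_k$, shows that $|b_j|$ is at most a constant times $\max_i|\theta_i|^{l+1-j}$. Moreover $|t+a_r|\leq\max(|t+a|,r)$. By Step~1 this proves \eqref{a2} over $U_\infty\times\{|t|\leq1\}$. Elsewhere \eqref{a2} holds because its left side is at most $1$ and $\nm s$ is bounded below. We take $B_1\geq1$.

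\smallskip\noindent
{\sc Step 4: The leading coefficient.}
Carry out this construction for a sequence of values of $r$ tending to $0$. After passing to a subsequence, each $\snm{g_j}$ converges. At least one of the limits is positive. Let $j_0$ be the largest index with a positive limit, and call this limit $2\eta_1$. Replace $f$ by
\[
f'=\sum_{j\leq j_0}g_jT_1^{\,j+l-j_0}T_0^{\,j_0-j}.
\]
Then \eqref{a1} still holds, and \eqref{a3} holds far enough along the sequence. Put
\[
r'=\max\Bigl(r,\ \max_{j>j_0}\snm{g_j}^{1/(l+1)}\Bigr),
\]
so that $r'\to0$. Where $|t|\leq1$ we have $\nm{f'}\leq\max(\nm f,(r')^{l+1})$, and where $|t|>1$ we have $\nm s=1$. Hence $f'$ satisfies \eqref{a2} with $r'$ in place of $r$. A section that works for one value of $r$ works for all larger values, so the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{metric}]
Put $\alpha=1/m$, $B=B_1^{1/m}$ and $\eta=\eta_1^{1/m}$. Given $r$, take $k$ and $f$ from \eqref{aux} and put $\varepsilon=r^{n+1+\alpha}$.

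Let $\sigma_i\in H^0(Y_k,\Lambda^{im})$ be the coefficients of the characteristic polynomial of $f$ with respect to $W_k\times\bP^1\to Y_k$. Choose $q$ divisible by all the $im$ and so large that the integral model of $\Lambda^q$ on $W\times\bP^1$ is globally generated. Let $\Sigma\subset H^0(Y_k,\Lambda^q)$ be the finite set consisting of the sections $\sigma_i^{q/im}$ and of a system of such integral generators multiplied by a constant of absolute value $\varepsilon^q$. All elements of $\Sigma$ have norm at most $1$. Define
\[
\sM=\{v\in\Lambda^{-1}\mid v^q\gamma^*F\in\sO^+\text{ for all }F\in\Sigma,\ \gamma\in\Gamma\}.
\]
This is $\Gamma$-invariant. An element $\gamma\in p^k\Gamma$ acts on $Y_k$ only through the translation of $t$, so $\snm{\gamma^*F-F}\leq|c(\gamma)|$. This is less than $\varepsilon^q$ for all $\gamma$ in an open subgroup. Hence finitely many $\gamma$ suffice to define $\sM$, and $\sM$ is a Fubini--Study lattice on $Y_k$.

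Let $\Phi(y)$ be the maximum of $\nm f^{1/m}$ on the fibre of $W_k\times\bP^1$ above $y\in Y_k$. By $(\star\star)$ the norm of $\sM$ is $w\nm\cdot$, where
\[
w(y)=\max\Bigl(\varepsilon,\ \sup_{\gamma\in\Gamma}\Phi(\gamma y)\Bigr).
\]
The functions $\nm s$ and $\nm\tau$ are $\Gamma$-invariant, and $(l+1)/m=n+1+\alpha$. So \eqref{m1} follows from \eqref{a2}.

At infinity $f$ restricts to $g_l$, and $\Gamma$ acts by deck transformations of $\wt W_k\to W$. Thus $w(x)^m$ is at least the maximum of $\nm{g_l}$ on the whole fibre of $W_k\to W$ above $x\in W$. By $(\star\star)$ and \eqref{a3} there are $i\geq1$ and $\sigma\in H^0(W,\sL^{im})$ such that $w^{im}\geq\nm\sigma$ on $W$ and $\snm\sigma\geq\eta_1^i$. Write $\sigma$ as a constant times a section over the integral model with non-zero reduction. As the special fibre is integral, the latter section is invertible on a non-empty affine open subset of $\fV$. On its generic fibre $\nm\sigma=\snm\sigma$, and this gives \eqref{m2}.
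\end{proof}

\section{The number of zeros}

\begin{thm}\label{main}
Let $X$ be a smooth complex projective variety of dimension $n\geq1$ and let $\theta\in H^0(X,\Omega_X)$. Then $\vol(X)\leq(n+1)^{n-1}\length Z(\theta)$.
\end{thm}

\begin{proof}
We may assume that $Z(\theta)$ has finite length $\mu$. Suppose that $\vol(X)>(n+1)^{n-1}\mu$. By Fujita's approximation theorem \cite[11.4.4]{Laz04} there is a decomposition $\pi^*K_X=A+D$ with $A$ ample, $D$ effective and $A^n>(n+1)^{n-1}\mu$. After blowing up further and moving a small exceptional divisor from $A$ to $D$, we are in the situation of \eqref{setup}.

Let $B$, $\eta$, $\alpha$ be as in \eqref{metric}. We make the following choices, in this order. Take non-zero $\lambda,\lambda'\in\sO_C$ with $|\lambda|B<1$ and $|\lambda'|<\eta$. Take $N$ as in \eqref{nonvan} for the element $p\lambda\lambda'$. Take $r\in|C^\times|$ with $r^\alpha\leq|p|^N$. Finally take $\sM$ and $V'$ as in \eqref{metric}. Being invariant, $\sM$ descends to $P$.

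We first show that
\begin{equation}\label{Pvan}
H^n(P,\sM/p^N)\ \text{ is almost zero.}
\end{equation}
The terms of the \v Cech nerve of $\wt Y\to P$ are the spaces $\wt Y\times\Gamma^i$, and $\sM$ is pulled back to them from $\wt Y$. Each of them is the limit of the tower of finite \'etale covers $Y_k\times(\Gamma/p^k\Gamma)^i$. These are smooth and projective of dimension $n+1$, the bundle $\Lambda$ is ample on them, and for $k\gg0$ the lattice $\sM$ is Fubini--Study. By \eqref{van} their cohomology with values in $\sM/p^N$ is almost zero in degrees $\leq n$. This passes to the limit \cite[Lemma 3.16]{Sch13}, and the \v Cech spectral sequence gives \eqref{Pvan}.

Now cover $P$ by the open sets
\[
P_1=\{\nm s\geq r\}\subset P^\circ\qquad\text{and}\qquad P_2=\{\nm s\leq r\}.
\]
Let $v$ be a local section of $\sF$ over $P_1$. Then $\lambda\tau v$ is a section of $\Lambda^{-1}$, and $(\star)$ and \eqref{m1} give
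\[
w\,\nm{\lambda\tau v}\leq|\lambda|\,B\,\nm s^\alpha<\nm s^\alpha.
\]
So multiplication by $\lambda\tau$ maps $\sF$ into $\sM$ over $P_1$, and into $p^N\sM$ over $P_1\cap P_2$. Thus $\lambda\tau\kappa$ defines a class in $H^n(P_1,\sM/p^N)$ whose restriction to $P_1\cap P_2$ is zero. By the Mayer--Vietoris sequence it extends to $P$. By \eqref{Pvan} it is therefore killed by $p$.

The section at infinity lies in $P_1$. Over $V'$, multiplication by $\lambda'$ maps $\sM$ into $(\sL^{-1})^+$, by \eqref{m2}. Restricting to $V'$ we find that $p\lambda\lambda'\delta$ is zero in $H^n(V',\sO^+/p^N)$. This contradicts the choice of $N$.
\end{proof}

\section{Ball quotients and varieties with finite Albanese morphism}

\begin{thm}\label{sharp}
For every $n\geq1$ there are a smooth compact quotient $X$ of the complex $n$-ball and a one-form on $X$ with exactly $\vol(X)/(n+1)^{n-1}$ zeros, all of them simple.
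\end{thm}

\begin{proof}
For $n=1$ take a general one-form on a curve of genus at least $2$. For $n\geq2$ take a cocompact arithmetic lattice of the simplest type in ${\rm PU}(n,1)$. By results of Kazhdan and Eyssidieux it has a torsion-free subgroup of finite index such that the Albanese morphism of the quotient $X$ is an immersion, see \cite[\S1 and \S3]{LIP24}. Then $\Omega_X$ is globally generated, so a general one-form has exactly $c_n(\Omega_X)$ zeros, all simple.

By Hirzebruch proportionality \cite{Hir58} the Chern numbers of $X$ are proportional to those of $\bP^n$, for which $c_1^n=(n+1)^n$ and $c_n=n+1$. As $K_X$ is ample, we get $\vol(X)=K_X^n=(n+1)^{n-1}c_n(\Omega_X)$.
\end{proof}

\begin{cor}\label{alb}
Let $X$ be a smooth complex projective variety of dimension $n\geq1$ whose Albanese morphism is finite, for instance a smooth subvariety of an abelian variety. Then
\[
\vol(X)\leq(n+1)^{n-1}(-1)^n\chi_{\rm top}(X),
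\]
and the constant cannot be lowered for any $n$ among varieties with finite Albanese morphism.
\end{cor}

\begin{proof}
We use an observation of Simpson, cf.\ \cite[\S2.2]{LIP24}. The Albanese variety has only countably many abelian subvarieties. So it carries a one-form that does not restrict to zero on any of those of positive dimension. Let $\theta$ be its pull-back to $X$. If $Z(\theta)$ contained a curve, the form would restrict to zero on the abelian subvariety generated by the image of that curve. Hence $Z(\theta)$ is finite, of length $(-1)^n\chi_{\rm top}(X)$, and \eqref{main} applies. Equality holds for the varieties in the proof of \eqref{sharp}.
\end{proof}

\begin{cor}
Let $X$ be a smooth complex projective variety of dimension $n\geq 1$, and let $X\to E$ be a morphism to an elliptic curve with finitely many critical points. Then the sum of their Milnor numbers is at least $\vol(X)/(n+1)^{n-1}$.
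\end{cor}

\begin{proof}
Apply \eqref{main} to the pull-back of a non-zero one-form on $E$.
\end{proof}

\end{document}
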